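\documentclass[11pt,reqno]{amsart}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}
\usepackage{mathtools,amsmath,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\OT}{\mathrm{OT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal Transport in three dimensions]{Exact Optimal Transport in three dimensions\\ in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Optimal Transport problem with squared Euclidean cost, between two measures on $n$ points of $\R^3$, can be solved exactly in deterministic time $O(n^{1+\delta})$ for every $\delta>0$, when the coordinates and masses are polynomially bounded integers. For points of the unit cube, accuracy $\varepsilon$ costs $O(n^{1+\delta}\varepsilon^{-\delta})$. The main ingredient is a covering theorem: whatever the feasible dual variables, the small entries of the matrix of reduced costs can be covered by submatrices with small entries whose total side length is almost linear. We derive it from a rigidity property of convex functions of three variables. The covering theorem is false in dimension four, and an almost-linear transport algorithm in that dimension would solve Hopcroft's point-line incidence problem in almost-linear time.
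\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the complexity of discrete Optimal Transport (OT) between two measures supported on $n$ points of $\R^3$, with the cost $C_{ij}=|x_i-y_j|^2$. The optimal value is the squared $2$-Wasserstein distance, a standard way to compare shapes, volumetric images and particle distributions~\cite{PC}. The input consists of $O(n)$ numbers, and some optimal plan has fewer than $2n$ nonzero entries. The linear program, however, has $n^2$ variables.

First-order methods, starting with Sinkhorn's algorithm~\cite{Cut}, work with all these variables. Chambolle and Contreras~\cite{CC} proved that Bregman primal-dual methods reach accuracy $\varepsilon$ in $\tilde O(n^{5/2}\|C\|/\varepsilon)$ operations, where $\|C\|=\max_{ij}C_{ij}$. They raised the question of a competitive $O(n^2/\varepsilon)$ method, a rate attained in theory, up to logarithms, in~\cite{JST}. Their motivation is that exact solvers do not scale to large instances. The almost-linear algorithms for minimum-cost flow~\cite{CKL,BCK} solve OT exactly in time $n^{2+o(1)}$, which is essentially optimal for an arbitrary cost matrix.

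To go below $n^2$ one must use the geometry. A line of work begun by Vaidya~\cite{Vai} speeds up combinatorial algorithms with weighted nearest-neighbor structures. For unit masses and bounded integer coordinates, Sharathkumar and Agarwal~\cite{SA} need about $n^{3/2}$ operations of such a structure. With the structures of~\cite{AM}, this gives time $n^{3/2+\delta}$ in the plane and $n^{11/6+\delta}$ in $\R^3$. Lahn and Raghvendra~\cite{LR} noted that no exact algorithm below $n^{3/2}$ was known in any dimension $d\ge2$.

Another approach is to replace the complete bipartite graph by a smaller network. On a full cubic grid, separability of the cost gives a network with $O(n^{4/3})$ arcs~\cite{ABGV}. For arbitrary points, a well-separated pair decomposition~\cite{CK} gives a $(1+\varepsilon)$-approximation with $O(n/\varepsilon^3)$ arcs~\cite{AFP}. Sparse multiscale solvers~\cite{Sch,XDLZ} are effective in practice, but we know of no almost-linear worst-case bound for them.

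Dimension three presents a particular obstacle. The power diagram of $n$ weighted sites has linear size in the plane, but can have quadratic size in $\R^3$. Merely checking that given dual variables are feasible amounts to $n$ half-space emptiness queries in $\R^4$, for which the classical range-searching bound is $n^{4/3+\delta}$~\cite{AM}. Table~\ref{tab} collects the bounds above.

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\hline\hline
Paper & instances & accuracy & time\\ \hline
\cite{CC} & any cost & additive $\varepsilon$ & $\tilde O(n^{5/2}\|C\|/\varepsilon)$\\
\cite{JST} & any cost & additive $\varepsilon$ & $\tilde O(n^{2}\|C\|/\varepsilon)$\\
\cite{CKL,BCK} & any cost & exact & $n^{2+o(1)}$\\
\cite{SA} with \cite{AM} & $\R^3$, unit masses & exact & $O(n^{11/6+\delta})$\\
\cite{ABGV} with \cite{CKL} & $\R^3$, full cubic grid & exact & $n^{4/3+o(1)}$\\
\cite{AFP} with \cite{CKL} & $\R^3$ & factor $1+\varepsilon$ & $(n/\varepsilon^3)^{1+o(1)}$\\
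{\bf This paper} & $\R^3$ & exact & $O(n^{1+\delta})$\\ \hline\hline
\end{tabular}
\caption{Running times for polynomially bounded integer data.}
\label{tab}
\end{table}

\subsection{Contributions}
Our main result is Theorem~\ref{thm:main}. For points of $\{0,\dots,\Delta\}^3$ and integer masses with total $M$, an optimal plan and optimal dual variables can be computed deterministically in time
\[
O\big(n^{1+\delta}\Delta^{\delta}\log^{O(1)}M\big)\qquad\text{for every fixed }\delta>0 .
\]
No assumption is made on how the points or the masses are distributed.

The algorithm rests on a geometric result, Theorem~\ref{thm:cover}, which compresses the matrix of reduced costs for arbitrary feasible dual variables. The compressed matrix is accurate only within a factor $4$. This suffices, because an exact solution of the compressed problem removes a quarter of the remaining dual error. The same theorem bounds the number of vertex-facet incidences of a four-dimensional lattice polytope (Proposition~\ref{prop:poly}).

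Finally, we show that the covering theorem fails in $\R^4$, and that OT in $\R^4$ is at least as hard as Hopcroft's problem (Theorem~\ref{thm:four}). Thus, unless Hopcroft's problem on integer inputs has an almost-linear algorithm, exact quadratic OT has one precisely in dimensions $d\le3$.

These results are asymptotic. The dependence of the constants on $\delta$ comes from a compactness argument and is not explicit, and we make no claim about practical performance.

\section{Covering the small entries of a matrix}\label{sec:cover}

We say that a real matrix $S$, indexed by $I\times J$, has \emph{dimension at most $d$} if
\begin{equation}\label{eq:rep}
S_{ij}=\phi_i+\psi_j-\la x_i,y_j\ra,\qquad \phi_i,\psi_j\in\R,\quad x_i,y_j\in\R^d .
\end{equation}
Such a matrix is always given through a representation~\eqref{eq:rep}. The property passes to submatrices and to multiples. The reduced costs $|x_i-y_j|^2-u_i-v_j$ of a transport problem in $\R^d$ have dimension at most $d$.

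A \emph{block} is a nonempty set $b=A\times B\subset I\times J$. Its \emph{size} is $|A|+|B|$, and its \emph{height} is $\sigma(b)=\max_{(i,j)\in b}S_{ij}$. Throughout the paper, implied constants may depend on $\delta$.

\begin{theorem}\label{thm:cover}
Fix $\delta>0$. Let $S$ have dimension at most $3$, at most $n$ rows and $n$ columns, and entries in $[0,U]$. Given $0<t\le U$, one can compute blocks of height less than $2t$ that cover every $(i,j)$ with $S_{ij}\le t$. Their total size, and the number of arithmetic operations, are $O(n(U/t)^\delta)$.
\end{theorem}

The algorithm lowers the height of the blocks by a large constant factor at each step. The next lemma reduces one step to a problem of constant size.

\begin{lemma}\label{lem:normal}
Let $S$ have dimension at most $3$ and entries in $[0,1]$. In $O(|I|+|J|)$ operations one finds a representation~\eqref{eq:rep} with $(x_i,\phi_i),(y_j,\psi_j)\in[-4,4]^4$. For a fixed integer $R\ge1$, the rows and the columns can then each be split, in linear time, into at most $(209R)^4$ classes, so that $S$ varies by at most $1/R$ on every product of two classes.
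\end{lemma}

\begin{proof}
We have $S_{ij}=(S_{i1}-S_{11})+S_{1j}-\la x_i-x_1,y_j-y_1\ra$. We may therefore assume $|\phi_i|,|\psi_j|\le1$ and $|\la x_i,y_j\ra|\le2$.

Choose a basis $e_1,\dots,e_r$, $r\le3$, of the span of the $x_i$ greedily, taking for $e_l$ a vector $x_i$ farthest from the span of $e_1,\dots,e_{l-1}$. If $e_l^*$ are the Gram--Schmidt vectors, then $|\la x_i,e_l^*\ra|\le|e_l^*|^2$ for all $i$. The coefficients in $x_i=\sum_l a_le_l$ thus satisfy $|a_l|\le1+\sum_{k>l}|a_k|$, so $|a_l|\le4$. Replace $x_i$ by $(a_l)_l$ and $y_j$ by $(\la e_l,y_j\ra)_l$, padded with zeros. This preserves the inner products.

For the last assertion, use the cells of a grid of mesh $h=1/(26R)$ in $[-4,4]^4$. On a product of two cells, $S$ varies by at most $(1+1+12+12)h$.
\end{proof}

We call these the \emph{classes of resolution $R$}. The essential point is that good covers exist. Give the rows and columns positive weights. The weight $\omega(b)$ of a block is the sum of the weights of its rows and columns.

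\begin{proposition}\label{prop:exist}
For every $\delta>0$ there is $\eta=\eta(\delta)\in(0,1)$ with the following property. Let $S$ have dimension at most $3$ and $N$ entries, all in $[0,\sigma]$. Let $W$ be the total weight of its rows and columns, and let $0<t\le\sigma$. Then the entries $S_{ij}\le t$ can be covered by blocks of height at most $t/\eta$ and total weight at most $(1+\ln N)(\sigma/t)^\delta W$.
\end{proposition}

The proof is in Appendix~\ref{app:exist}. Given $\delta$, put $\eta=\eta(\delta/4)$ and fix an integer $K$ such that
\begin{equation}\label{eq:K}
K\ge3/\eta,\qquad 1+8\ln(209K^2)\le K^{\delta/2}.
\end{equation}

\begin{algorithm}[ht]
\caption{Covering the entries $S_{ij}\le t$}\label{alg:cover}
\begin{algorithmic}[1]
\STATE $\mathcal B\leftarrow\{I\times J\}$, \ $\sigma\leftarrow U$
\WHILE{$\sigma\ge K^2t$}
\FOR{each block $b$ of the current family $\mathcal B$}
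\STATE Form the classes of resolution $K^2$ of $S|_b/\sigma$. Keep one representative of each class, weighted by the cardinality of the class.
\STATE In the submatrix of representatives, find by exhaustive search a lightest cover of the entries $\le2\sigma/K^2$ by blocks of height $\le\sigma/K-\sigma/K^2$.
\STATE Expand the representatives to their classes, and replace $b$ by the resulting blocks.
\ENDFOR
\STATE $\sigma\leftarrow\sigma/K$
\ENDWHILE
\STATE For each $b\in\mathcal B$, form the classes of resolution $2K^2$ of $S|_b/\sigma$. Output the products of two classes whose representative entry is at most $3t/2$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Algorithm~\ref{alg:cover} maintains the invariant that the blocks of $\mathcal B$ have height at most $\sigma$ and cover the entries $S_{ij}\le t$. Indeed, inside the loop every entry differs from its representative by at most $\sigma/K^2$, and $t\le\sigma/K^2$.

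Apply Proposition~\ref{prop:exist} to the submatrix of representatives, with exponent $\delta/4$ and threshold $2\sigma/K^2$. By~\eqref{eq:K}, it gives a cover of height at most $2\sigma/(\eta K^2)\le\sigma/K-\sigma/K^2$, whose weight is at most $K^\delta$ times the size of $b$. The weight of a cover equals its size after expansion. After $g$ passes, the total size is therefore at most $2nK^{\delta g}$, and $K^g\le U/t$.

The exhaustive search involves a matrix of bounded size, so the work on each block is linear in its size. Summing over the passes gives $O(n(U/t)^\delta)$. The last line multiplies the size by a constant. There, each entry differs from its representative by at most $\sigma/(2K^2)<t/2$, so the output is correct.
\end{proof}

We always apply Lemma~\ref{lem:normal} to the original representation restricted to $b$. For rational data with $L$ bits, all numbers in the algorithm then have $O(L+\log n)$ bits.

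\subsection{Contact sets of convex functions}
Proposition~\ref{prop:exist} follows by compactness from a statement about convex functions. Let $\Omega=[-4,4]^3$, and let $\phi,\psi:\Omega\to\R$ be convex and Lipschitz, with
\begin{equation}\label{eq:s}
s(x,y):=\phi(x)+\psi(y)-\la x,y\ra\ge0\qquad\text{on }\Omega\times\Omega .
\end{equation}
The \emph{contact set} is $Z=\{s=0\}$. For nonempty $A,B\subset\Omega$, put $\sigma(A,B)=\sup_{A\times B}s$.

\begin{theorem}\label{thm:rigid}
Let $\delta>0$, and let $\omega_1,\omega_2$ be finite Borel measures on $\Omega$. Suppose that a finite Borel measure $\pi$ on $Z$ satisfies
\begin{equation}\label{eq:frost}
\pi(A\times B)\le\sigma(A,B)^\delta\big(\omega_1(A)+\omega_2(B)\big)
\end{equation}
for all nonempty Borel sets $A,B\subset\Omega$ with $\sigma(A,B)<1/4$. Then $\pi=0$.
\end{theorem}

The proof is in Appendices~\ref{app:loop} and~\ref{app:rigid}. In outline, a nonzero $\pi$ would be concentrated on pairs $(x,y)$ at which both sections of $Z$ are planar convex sets, with $x$ and $y$ at smooth points of their boundaries. An entropy argument finds a path of five such pairs that nearly closes up. In three dimensions an exact identity along this path makes $s$ negative between its two ends, contradicting~\eqref{eq:s}.

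\begin{remark}[Related ideas]
We pass from covers to measures as in Howroyd's proof of Frostman's lemma~\cite{How}. The entropy argument is inspired by local entropy averages~\cite{HS} and by the product structure of conditional measures in the work of Einsiedler and Katok~\cite{EK}. Forbidden ordered paths were used to bound incidences by Pach and Tardos~\cite{PT}. Our proofs do not invoke the results of these papers.
\end{remark}

\section{Application to Optimal Transport}\label{sec:OT}

Let $x_1,\dots,x_n,y_1,\dots,y_n\in\{0,\dots,\Delta\}^3$, and let $\mu,\nu\in\Z_+^n$ both have total mass $M$, where $\Delta,M\ge2$. The costs $C_{ij}=|x_i-y_j|^2$ lie in $[0,\bar C]$, with $\bar C=3\Delta^2$. The problem and its dual are
\begin{equation}\label{eq:OT}
\begin{aligned}
\OT(C)&=\min\{\la C,X\ra: X\ge0,\ X\one=\mu,\ X^\top\one=\nu\}\\
&=\max\{\la u,\mu\ra+\la v,\nu\ra: u_i+v_j\le C_{ij}\text{ for all }i,j\}.
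\end{aligned}
\end{equation}

The cost of Theorem~\ref{thm:cover} depends on the largest entry of the matrix, so we need to keep the dual variables bounded. Bounds of this kind for optimal dual variables appear in~\cite{JST} and~\cite[Lemma~3.1]{CC}. We need a version for feasible ones.

\begin{lemma}\label{lem:clip}
From an integral feasible pair $(u,v)$ one computes, in $O(n)$ operations, an integral feasible pair $\mathrm{clip}(u,v)\in[-\bar C,0]^n\times[0,\bar C]^n$ whose dual value is at least as large.
\end{lemma}

\begin{proof}
Add opposite constants to $u$ and $v$ so that $\max_iu_i=0$. Feasibility then gives $v_j\le\bar C$. Replace $u_i$ by $\max\{u_i,-\bar C\}$ and $v_j$ by $\max\{v_j,0\}$. If either $u_i$ or $v_j$ has changed, their new sum is at most $0\le C_{ij}$.
\end{proof}

We use the following theorem of van den Brand et al.~\cite[Theorem~1.1]{BCK}, which derandomizes~\cite{CKL}. In a graph with $m$ arcs, integral demands and capacities bounded by $U_1$, and integral costs bounded by $U_2$ in absolute value, an exact (integral) minimum-cost flow can be computed deterministically in time $m^{1+o(1)}\log U_1\log U_2$.

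\begin{lemma}\label{lem:flow}
Suppose that blocks of total size $m$ cover all pairs $(i,j)$, and that each block has an integer price in $[0,U]$. Let $T_{ij}$ be the least price of a block containing $(i,j)$. Then integral optimal primal and dual solutions of $\OT(T)$ can be computed in time $m^{1+o(1)}\log^{O(1)}(MU)$. The plan has at most $m$ nonzero entries.
\end{lemma}

\begin{proof}
Create a node for each row, each column and each block. For a block $b=A\times B$, add arcs $i\to b$ for $i\in A$, with the price of $b$ as cost, and arcs $b\to j$ for $j\in B$, with cost zero. Compute a minimum-cost flow with supplies $\mu$ and demands $\nu$, and let $V$ be its cost. Capacities equal to $M$ impose no restriction, so we regard the arcs as uncapacitated. Pairing greedily the flow entering and leaving each block gives a plan $X$ with at most $m$ nonzero entries and $\la T,X\ra\le V$.

The residual graph has no negative cycle. Join a new root to every node by an arc of cost zero, and let $D$ be the distance from the root. Then $D_j-D_i\le T_{ij}$ for every row $i$ and column $j$. Along each arc that carries flow, $D$ increases by exactly the cost of the arc. Hence $u'_i=-D_i$, $v'_j=D_j$ is dual feasible with value $V$, and both solutions are optimal.

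To find $D$, compute a second minimum-cost flow, which sends one unit from the root to every node of the residual graph. Each node is reached by arcs carrying this flow, and these arcs are tight for $D$ by complementary slackness. A graph search recovers $D$.
\end{proof}

In Algorithm~\ref{alg:OT}, $U$ is the least power of two greater than $2\bar C$. The matrices $S$ and $T$ are never written out.

\begin{algorithm}[ht]
\caption{Exact Optimal Transport in $\R^3$}\label{alg:OT}
\begin{algorithmic}[1]
\STATE $u\leftarrow0$, \ $v\leftarrow0$
\LOOP
\STATE Let $S_{ij}=C_{ij}-u_i-v_j$.
\STATE For each $t\in\{\frac12\}\cup\{2,4,8,\dots,U\}$, apply Algorithm~\ref{alg:cover} to $S$, and give the resulting blocks the price $\lfloor t/2\rfloor$. These prices define $T$ as in Lemma~\ref{lem:flow}.
\STATE Compute optimal solutions $X$ and $(u',v')$ of $\OT(T)$.
\STATE If $\OT(T)=0$, return $X$ and $(u,v)$.
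\STATE $(u,v)\leftarrow\mathrm{clip}(u+u',v+v')$
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every fixed $\delta>0$, integral optimal primal and dual solutions of~\eqref{eq:OT} can be computed deterministically in time $O(n^{1+\delta}\Delta^\delta\log^{O(1)}M)$.
\end{theorem}

\begin{proof}
Suppose that at the start of an iteration $(u,v)$ is integral, feasible, and in the box of Lemma~\ref{lem:clip}. This holds initially. Then $S$ has integer entries in $[0,U)$. We claim that
\begin{equation}\label{eq:sandwich}
T_{ij}\le S_{ij}\le4T_{ij}\qquad\text{for all }i,j.
\end{equation}
A zero entry is covered for $t=1/2$, at price zero. An entry in $[2^k,2^{k+1})$ is covered for $t=2^{k+1}$, at price $2^k$. This proves the first inequality. A block of price zero has height less than $1$, hence height zero. A block of price $t/2$ has height less than $2t$. This proves the second.

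Since $u'_i+v'_j\le T_{ij}\le S_{ij}$, the pair $(u+u',v+v')$ is feasible, and the assumption propagates. The dual error is
\[
G=\OT(C)-\la u,\mu\ra-\la v,\nu\ra=\OT(S),
\]
and~\eqref{eq:sandwich} gives $G/4\le\OT(T)\le G$. The update increases the dual value by at least $\OT(T)$, so the next error is at most $3G/4$. The error is a nonnegative integer, initially at most $M\bar C$. The algorithm therefore stops after $O(\log(M\Delta))$ iterations. At that point $\la S,X\ra\le4\la T,X\ra=0$, so $X$ and $(u,v)$ are optimal.

Use Theorem~\ref{thm:cover} with exponent $\delta/4$. Each iteration then produces blocks of total size $m=O(n\Delta^{\delta/2}\log\Delta)$, and Lemma~\ref{lem:flow} gives the stated time.
\end{proof}

\begin{remark}[Real coordinates]
Let the points lie in $[0,1]^3$ and let $\mu/M$, $\nu/M$ be the probability marginals. Rounding each coordinate to the nearest multiple of $1/\Delta$ changes every cost by at most $6/\Delta$. With $\Delta=\lceil12/\varepsilon\rceil$ we obtain an exactly feasible, $\varepsilon$-optimal plan in time $O(n^{1+\delta}\varepsilon^{-\delta}\log^{O(1)}M)$.
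\end{remark}

\begin{remark}[Related ideas]
Replacing a complete bipartite subgraph by one extra node goes back to Feder and Motwani~\cite{FM}. It was combined with almost-linear flow algorithms for unweighted geometric matching in~\cite{CCCK}. Improving dual variables by solving a coarse version of the residual problem is the principle behind cost scaling~\cite{GT}, and a related boosting scheme for transshipment appears in~\cite{Zuz}. What makes these ideas applicable here is Theorem~\ref{thm:cover}.
\end{remark}

\section{Extensions and limits}

\subsection{Dimension four}
\emph{Hopcroft's problem} asks whether one of $n$ given points of the plane lies on one of $n$ given lines. It can be solved in time $O(n^{4/3})$~\cite{CZ}, and is a standard source of conditional lower bounds in geometry~\cite{Eri}. We consider inputs whose coordinates, slopes and intercepts are integers of size $n^{O(1)}$. We know of no almost-linear algorithm for this case.

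\begin{theorem}\label{thm:four}
Theorem~\ref{thm:cover} is false for matrices of dimension at most $4$. Moreover, Hopcroft's problem reduces in time $\tilde O(n)$ to computing the optimal value of one OT problem with squared Euclidean cost and unit masses, between two lists of $2n+1$ points of $\Z^4$ with coordinates of size $n^{O(1)}$.
\end{theorem}

\begin{proof}
Write $P=(a,m)$ for a point, and $L=(\beta,k)$ for the line $m=\beta a+k$. As in~\cite{Eri}, we square the incidence relation. For any number $e_L$ attached to $L$,
\begin{equation}\label{eq:hop}
(\beta a+k-m)^2+e_La=m^2+k^2-2\la x_P,y_L\ra ,
\end{equation}
where $x_P=(a^2,a,am,m)$ and $y_L=(-\beta^2/2,\,-\beta k-e_L/2,\,\beta,\,k)$.

For the first assertion take $e_L=0$, the points of $\{1,\dots,N\}\times\{1,\dots,2N^2\}$, and the lines with $\beta\in\{1,\dots,N\}$, $k\in\{1,\dots,N^2\}$. The matrix~\eqref{eq:hop} has $O(N^3)$ rows and columns, nonnegative integer entries of size $O(N^4)$, and $N^4$ zeros. A block of zeros has a single row or a single column. Any cover for $t=1/2$ therefore has size at least $N^4$, which contradicts the bound of Theorem~\ref{thm:cover} for $\delta<1/4$.

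For the reduction, let $P_i=(a_i,m_i)$ and $L_j=(\beta_j,k_j)$ be the input. Horizontal and vertical lines are handled by sorting, so assume $\beta_j\ne0$. After a translation, $a_i,m_i\ge1$. Let $R$ bound all the input numbers in absolute value. Add the points and lines
\[
P_0=(0,0),\qquad P'_j=(-k_j/\beta_j,0),\qquad L_0=(0,0),\qquad L'_i=(m_i/a_i,0).
\]
Put $e=1/(2nR)$. Let $e_L=e$ for the lines $L'_i$, and $e_L=0$ for all others. We consider perfect matchings for the cost~\eqref{eq:hop}. The matching formed by the pairs $P_0L_0$, $P_iL'_i$ and $P'_jL_j$ costs $V=e\sum_ia_i\le1/2$.

If $P_i$ lies on $L_j$, exchange three of these pairs for $P_iL_j$, $P'_jL_0$ and $P_0L'_i$. The cost drops to at most $V-e$. Suppose instead that the input has no incidence. A matching that sends some $P_i$, $i\ge1$, to one of $L_0,\dots,L_n$ costs at least $1-enR\ge V$. Any other matching sends $P_1,\dots,P_n$ onto $L'_1,\dots,L'_n$, and also costs at least $V$.

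It thus suffices to know the optimal value within $e/3$. The cost~\eqref{eq:hop} differs from $|x_P-y_L|^2$ by a known row term and a known column term. The vectors $x_P,y_L$ have coordinates $O(R^2)$, so rounding them to multiples of $h$ changes the quadratic cost of a matching by $O(nR^2h)$. Take $h$ of order $n^{-2}R^{-3}$ and rescale.
\end{proof}

\subsection{Partial transport}
Suppose that $\mu$ and $\nu$ have total masses $M_1$ and $M_2$, and that only an integer amount $M_0\le\min\{M_1,M_2\}$ must be moved. As in~\cite{CAG}, add a row of mass $M_2-M_0$ and a column of mass $M_1-M_0$. Their entries cost zero, except for the common entry, which costs $1$. In Algorithm~\ref{alg:OT}, make each of the $2n+1$ new entries a block on its own, priced at its reduced cost. Then~\eqref{eq:sandwich} still holds, and so does Theorem~\ref{thm:main}, with $M=M_1+M_2$.

\subsection{Four-dimensional polytopes}
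Let a $4$-polytope have $f_0$ vertices, $f_3$ facets and $f_{03}$ vertex-facet incidences. Ziegler~\cite{Zie} asked whether $f_{03}/(f_0+f_3)$ is bounded. The covering theorem shows that this ratio cannot grow as a power of the size of the coordinates.

\begin{proposition}\label{prop:poly}
For every $\delta>0$, a $4$-polytope with vertices in $\{0,\dots,\Delta\}^4$ satisfies $f_{03}=O(\Delta^\delta(f_0+f_3))$.
\end{proposition}

\begin{proof}
The facet inequalities can be written with integer coefficients of size $\Delta^{O(1)}$. Sort them into eight groups by the position and sign of the first nonzero coordinate of the normal, and divide each by the absolute value of that coordinate. For each group, the matrix of slacks at the vertices has dimension at most $3$. Its nonzero entries lie between $\Delta^{-O(1)}$ and $\Delta^{O(1)}$. By Theorem~\ref{thm:cover}, its zeros are covered by blocks of zeros of total size $O(\Delta^\delta(f_0+f_3))$. Three facets share at most two vertices, so the number of entries of such a block is at most twice its size.
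\end{proof}

\section{Conclusions}

Quadratic Optimal Transport with polynomially bounded integer data can be solved exactly in almost-linear time up to dimension three, and is at least as hard as Hopcroft's problem from dimension four on. We have not shown that the factor $\Delta^\delta$ can be replaced by a power of $\log\Delta$. A quantitative proof of Proposition~\ref{prop:exist} would be a step in that direction, and towards an implementable method. The unsquared distance in $\R^3$ is not covered by our argument. Neither are barycenters of three or more measures, whose constraint matrices are in general not totally unimodular~\cite{LHC}.

\appendix
\section{Proofs of the main results}

\subsection{An entropy lemma}\label{app:loop}

Call a triple of real numbers $(r,r',r'')$ \emph{lopsided} if $r''\ne r$ and $r'=r+\theta(r''-r)$ for some $\theta\in[0,1/5]$. Let $E\subset\Omega\times\Omega$ be a Borel set, and let $p,q:\Omega\to[0,1)$ be Borel maps. A \emph{loop} in $E$ consists of five pairs
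\begin{equation}\label{eq:loop}
(x_0,y_0),\ (x_0,y_1),\ (x_1,y_1),\ (x_1,y_2),\ (x_2,y_2)\ \in E
\end{equation}
such that $(p_2,p_0,p_1)$ and $(q_0,q_2,q_1)$ are lopsided, where $p_l=p(x_l)$ and $q_l=q(y_l)$. In the $(p,q)$-plane this is an axis-parallel path that goes around a rectangle and meets itself near its starting point.

\begin{lemma}\label{lem:loop}
Let $(x,y)$ be a random element of $E$, let $\delta>0$, and let $K\ge44^{8/\delta}$ be an integer. Put $P_i=\lfloor K^ip(x)\rfloor$ and $Q_j=\lfloor K^jq(y)\rfloor$. Let $\Pr(Q_N\mid x)$ denote the conditional probability, given $x$, of the value that $Q_N$ takes, and define $\Pr(P_N\mid y)$ likewise. Suppose that, with probability tending to one as $N\to\infty$,
\begin{equation}\label{eq:dim}
\Pr(Q_N\mid x)<K^{-\delta N/2}\quad\text{and}\quad\Pr(P_N\mid y)<K^{-\delta N/2}.
\end{equation}
Then $E$ contains a loop.
\end{lemma}

\begin{proof}
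Let $\alpha_i=P_{i+1}-KP_i$ and $\beta_j=Q_{j+1}-KQ_j$ be the digits of $p(x)$ and $q(y)$ in base $K$. Let $\rho_i$ be the conditional law of $\alpha_i$ given $(y,P_i)$, and $\rho'_j$ that of $\beta_j$ given $(x,Q_j)$. Call a law on the digits \emph{rich} if at least $22$ digits have probability at least $K^{-2}$.

\smallskip
\emph{Step 1: many levels are rich.} Let $r_j$ be the indicator that $\rho'_j$ is rich, and let $R=\sum_{j=0}^{N-1}r_j$. The sum $\sum_b\rho'_j(b)^{1/2}$ is always at most $K^{1/2}$. It is at most $21+K\cdot K^{-1}$ when $r_j=0$. Hence
\[
\mathbb E\big[(\rho'_j(\beta_j)K^{r_j})^{-1/2}\,\big|\,x,Q_j\big]\le22 .
\]
Since $\Pr(Q_N\mid x)=\prod_{j<N}\rho'_j(\beta_j)$, successive conditioning gives
\[
\mathbb E\big[(\Pr(Q_N\mid x)K^R)^{-1/2}\big]\le22^N.
\]
By Markov's inequality, $\Pr(Q_N\mid x)K^R\ge44^{-2N}\ge K^{-\delta N/4}$ with probability at least $1-2^{-N}$. Together with~\eqref{eq:dim}, this shows that $R\ge\delta N/4$ with probability tending to one. The same holds for the laws $\rho_i$. Let $\mathcal W_{ij}$ be the event that $\rho_i$ and $\rho'_j$ are both rich. For large $N$ we get
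\begin{equation}\label{eq:rich}
\frac1{N^2}\sum_{i,j<N}\Pr(\mathcal W_{ij})\ge\frac{\delta^2}{32}.
\end{equation}

\smallskip
\emph{Step 2: labels.} Given a rich law, fix $22$ digits of probability at least $K^{-2}$, and take two of them at the least distance $g$. At least ten of the others lie on the same side of this pair. Let $a''$ be the farthest of these, let $a'$ be the member of the pair nearer to $a''$, and let $a$ be the other member. Then $|a''-a|\ge11g$. If $r\in[a,a+1)$, $r'\in[a',a'+1)$ and $r''\in[a'',a''+1)$, then $r'$ lies between $r$ and $r''$, $|r'-r|\le2g$ and $|r''-r|\ge10g$. So $(r,r',r'')$ is lopsided.

Break ties by a fixed rule and call $(a,a',a'')$ the \emph{label} of the law. A law that is not rich gets the label $\varnothing$. Let $\chi_i$ and $\chi'_j$ be the labels of $\rho_i$ and $\rho'_j$. They are functions of $(y,P_i)$ and of $(x,Q_j)$ respectively, and each takes at most $K^3+1$ values.

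\smallskip
\emph{Step 3: a label says little about most digits of the other variable.} For each $i$, the chain rule for mutual information gives
\[
\sum_{j<N}I(\chi_i;\beta_j\mid x,Q_j)=I(\chi_i;Q_N\mid x)\le\ln(K^3+1).
\]
The $j$th term is the expected Kullback--Leibler divergence of the law of $\beta_j$ given $(x,Q_j,\chi_i)$ from $\rho'_j$. A symmetric bound holds for $\chi'_j$ and the digits $\alpha_i$.

Put $\gamma=1/(2K^2)$. Let $\mathcal N_{ij}$ be the event that the law of $\beta_j$ given $(x,Q_j,\chi_i)$ differs from $\rho'_j$ by at least $\gamma$ at some digit, or that the law of $\alpha_i$ given $(y,P_i,\chi'_j)$ differs from $\rho_i$ by at least $\gamma$ at some digit. By Pinsker's and Markov's inequalities,
\[
\frac1{N^2}\sum_{i,j<N}\Pr(\mathcal N_{ij})\le\frac{\ln(K^3+1)}{\gamma^2N}.
\]
Comparing with~\eqref{eq:rich} for large $N$, we can fix $i,j$ such that
\begin{equation}\label{eq:choice}
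\Pr(\mathcal W_{ij})>(1+2/\gamma)^6\Pr(\mathcal N_{ij}).
\end{equation}

\smallskip
\emph{Step 4: building the loop.} The \emph{vertical class} of a point of $E$ consists of the points of $E$ with the same $(x,Q_j,\chi_i)$. Its \emph{horizontal class} consists of those with the same $(y,P_i,\chi'_j)$. The quadruple $(P_i,Q_j,\chi_i,\chi'_j)$ is constant on every class of either kind.

Let $\mathcal B_0$ be the union of $\mathcal N_{ij}$ and the null set where the conditional law given one of the two classes is not carried by that class. Obtain $\mathcal B_{l+1}$ from $\mathcal B_l$ by adding the points at which $\mathcal B_l$ has conditional probability at least $\gamma$, given the vertical class or given the horizontal class. Then $\Pr(\mathcal B_{l+1})\le(1+2/\gamma)\Pr(\mathcal B_l)$. By~\eqref{eq:choice}, $\mathcal W_{ij}\setminus\mathcal B_6$ is not empty.

Consider a point of $\mathcal W_{ij}\setminus\mathcal B_{l+1}$. Given its vertical class, $\beta_j$ takes each of the three values in $\chi'_j$ with probability greater than $K^{-2}-\gamma=\gamma$, while $\mathcal B_l$ has probability less than $\gamma$. We can therefore move within the vertical class to a point of $\mathcal W_{ij}\setminus\mathcal B_l$ at which $\beta_j$ is any prescribed digit of $\chi'_j$. In the same way, a move within the horizontal class sets $\alpha_i$ to any prescribed digit of $\chi_i$.

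Start in $\mathcal W_{ij}\setminus\mathcal B_6$, with $\chi_i=(a,a',a'')$ and $\chi'_j=(b,b',b'')$. Make six moves, which set in turn
\[
\alpha_i=a',\quad\beta_j=b,\quad\beta_j=b'',\quad\alpha_i=a'',\quad\beta_j=b',\quad\alpha_i=a .
\]
The last five points visited have the form~\eqref{eq:loop}, and they share $P_i$ and $Q_j$. The next digits of $(p_2,p_0,p_1)$ are $(a,a',a'')$, and those of $(q_0,q_2,q_1)$ are $(b,b',b'')$. By Step~2, both triples are lopsided.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}\label{app:rigid}

Suppose that $\pi\ne0$. Condition~\eqref{eq:frost} is preserved if we restrict $\pi$ to a Borel set, or multiply $\pi,\omega_1,\omega_2$ by a common factor. We may therefore assume, also after each restriction, that $\pi$ is a probability measure. Write
\[
F_y=\{x\in\Omega:s(x,y)=0\},\qquad G_x=\{y\in\Omega:s(x,y)=0\}.
\]
These sets are compact and convex. The function $\phi$ is affine on $F_y$, and $\psi$ is affine on $G_x$. Consequently,
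\begin{equation}\label{eq:affine}
\begin{gathered}
\text{every $s(\cdot,y')$ is affine and nonnegative on $F_y$,}\\
\text{every $s(x',\cdot)$ is affine and nonnegative on $G_x$.}
\end{gathered}
\end{equation}
Since $Z$ is compact, the maps $y\mapsto F_y$ and $x\mapsto G_x$ are upper semicontinuous on the projections of $Z$, hence Borel for the Hausdorff metric. The sets defined from them below are Borel as well. Let $\pi_x$ be the conditional law of $y$ given $x$. For almost every $x$ it is carried by $G_x$. Each statement below also holds with the roles of $x$ and $y$ exchanged.

\smallskip
\emph{Step 1: the conditional laws are spread out.} Let $B_k$ be finitely many disjoint Borel subsets of $\Omega$, and let $r<1/4$. Assume that
\begin{equation}\label{eq:near}
G_x\cap B_k\ne\emptyset\quad\Longrightarrow\quad s(x,\cdot)\le r\ \text{ on }B_k .
\end{equation}
Then, for $0<\theta\le1$,
\begin{equation}\label{eq:spread}
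\pi\{(x,y): y\in B_k\text{ and }\pi_x(B_k)\ge\theta\text{ for some }k\}\le\frac{r^\delta}{\theta}\big(\omega_1(\Omega)+\omega_2(\Omega)\big).
\end{equation}
To see this, let $A_k=\{x:\pi_x(G_x\cap B_k)\ge\theta\}$. Then $s\le r$ on $A_k\times B_k$, and each $x$ belongs to at most $1/\theta$ of the sets $A_k$. Summing~\eqref{eq:frost} over $k$ gives~\eqref{eq:spread}.

\smallskip
\emph{Step 2: almost every pair is regular.} Call $(x,y)\in Z$ \emph{regular} if $F_y$ and $G_x$ are two-dimensional, and the tangent cones of $F_y$ at $x$ and of $G_x$ at $y$ are half-planes.

Partition the compact space of nonempty compact subsets of $\Omega$ into finitely many Borel sets of diameter at most $h$. Let $B_k$ be their preimages under $y\mapsto F_y$. If $G_x$ meets $B_k$, then $x$ is within distance $h$ of $F_{y'}$ for every $y'\in B_k$. As $s$ is Lipschitz, \eqref{eq:near} holds with $r=O(h)$. Let $h\to0$ in~\eqref{eq:spread}, and then $\theta\to0$. We find that, for almost every $x$, the law of $F_y$ under $\pi_x$ has no atom.

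By~\eqref{eq:affine}, $F_y$ is the same for all $y$ in the relative interior of $G_x$. For almost every $x$, the measure $\pi_x$ therefore vanishes on this relative interior and on every single point. This excludes $\dim G_x\le1$. If $\dim G_x=2$, its relative boundary has only countably many corners, so the tangent cone at $\pi_x$-almost every point is a half-plane.

Finally, $\nabla\psi=x$ on the interior of $G_x$. These interiors are thus disjoint, and $\dim G_x=3$ for only countably many $x$. For each of them $\pi(\{x\}\times G_x)=0$ by~\eqref{eq:frost}. With the symmetric argument for $F_y$, almost every pair is regular.

\smallskip
\emph{Step 3: the structure at a regular pair.} Put
\[
\hat x=(x,\phi(x),1),\qquad \check y=(-y,1,\psi(y)),
\]
so that $s(x,y)=\la\hat x,\check y\ra$ in $\R^5$. Define
\[
\mathcal U_y=\operatorname{span}\{\hat x':x'\in F_y\},\qquad\mathcal V_x=\operatorname{span}\{\check y':y'\in G_x\}.
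\]
Let $(x,y)$ be regular. Both spaces then have dimension three. For $x'\in F_y$ and $y'\in G_x$, the equalities $s(x,y)=s(x',y)=s(x,y')=0$ give
\[
0\le s(x',y')=-\la x'-x,y'-y\ra .
\]
Write the two tangent cones as $\R\tau+\R_+e$ and $\R\tau'+\R_+e'$. The inner product is nonpositive on their product, which forces $\la\tau,\tau'\ra=\la\tau,e'\ra=\la e,\tau'\ra=0$. The space $\R^3$ does not contain two orthogonal two-dimensional subspaces, so $\la e,e'\ra<0$. Thus, on $F_y\times G_x$, the function $s$ is a product of two affine functions that are positive on the relative interiors. We obtain:
\begin{enumerate}
\item[(a)] $s(x',y')>0$ if $x'$ and $y'$ lie in the relative interiors of $F_y$ and $G_x$;
\item[(b)] the inner product restricted to $\mathcal U_y\times\mathcal V_x$ has rank one;
\item[(c)] the spaces $\mathcal V_x^\perp$ and $\mathcal U_y^\perp$ are orthogonal to each other.
\end{enumerate}
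For (c), note that $\mathcal U_y\cap\mathcal V_x^\perp$ has dimension two by (b). The space $\mathcal V_x^\perp\subset\R^5$ also has dimension two, so $\mathcal V_x^\perp\subset\mathcal U_y$.

\smallskip
\emph{Step 4: real parameters.} Consider the countably many lines that are parallel to a coordinate axis and contain a rational point. Every two-dimensional convex set is crossed transversally, at a point of its relative interior, by one of them. Hence there are two lines and a radius $\varrho>0$ such that the following holds on a set $E$ of regular pairs of positive measure. The first line meets $G_x$ in a single point, and $G_x$ contains a disc of radius $\varrho$ centered at this point. The second line has the same property for $F_y$.

Parametrize the two lines affinely as $\zeta(p)$ and $\xi(q)$, so that their points in $\Omega$ have parameters in $[0,1)$. Let $\zeta(p(x))\in G_x$ and $\xi(q(y))\in F_y$ be the crossing points. This defines $p$ and $q$ on the Borel sets $X^*$ and $Y^*$ of all $x$ and $y$ with two-dimensional sections and the property just described. Set them to zero elsewhere. The function
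\[
\kappa(p,q)=s(\xi(q),\zeta(p))
\]
is continuous, and by (a) it is positive at $(p(x),q(y))$ for $(x,y)\in E$. Shrinking $E$, while keeping its measure positive, we may assume that all these points lie in one product of intervals on which
\begin{equation}\label{eq:kappa}
0<\kappa_0\le\kappa\le2\kappa_0 .
\end{equation}
Restrict $\pi$ to $E$ and normalize it.

\smallskip
\emph{Step 5: $E$ contains a loop.} Fix $K$ as in Lemma~\ref{lem:loop}, and let
\[
B_k=\{y\in Y^*:\lfloor K^Nq(y)\rfloor=k\}.
\]
Suppose that $y\in G_x\cap B_k$ and $y'\in B_k$, and put $f=s(\cdot,y')$ and $z=\xi(q(y))$. Since $f$ vanishes at $\xi(q(y'))$, we have $f(z)=O(K^{-N})$. Let $c=\varrho/\operatorname{diam}\Omega$. The points $x$, $z$ and $z-c(x-z)$ all lie in $F_y$, so~\eqref{eq:affine} gives $(1+c)f(z)-cf(x)\ge0$. Thus~\eqref{eq:near} holds with $r=O(K^{-N})$.

Apply~\eqref{eq:spread} with $\theta=K^{-\delta N/2}$. The first inequality in~\eqref{eq:dim} fails with probability $O(K^{-\delta N/2})$, and by symmetry so does the second. Lemma~\ref{lem:loop} provides a loop~\eqref{eq:loop}.

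\smallskip
\emph{Step 6: a loop is impossible.} Write $\zeta_l=\zeta(p_l)\in G_{x_l}$ and $\xi_l=\xi(q_l)\in F_{y_l}$, and set
\[
\lambda=\frac{s(x_2,\zeta_1)}{\kappa(p_1,q_2)},\qquad\lambda'=\frac{s(\xi_1,y_0)}{\kappa(p_0,q_1)} .
\]
The line $\zeta$ meets $G_{x_2}$ only at $\zeta_2$, and $p_1\ne p_2$, so $\lambda>0$. Likewise $q_1\ne q_0$ gives $\lambda'>0$.

The vector $\hat x_2-\lambda\hat\xi_2$ lies in $\mathcal U_{y_2}$ and is orthogonal to $\check\zeta_1$. The vector $\check\zeta_1\in\mathcal V_{x_1}$ is not orthogonal to all of $\mathcal U_{y_2}$, because $\kappa(p_1,q_2)>0$. Property (b) at $(x_1,y_2)$, and the symmetric argument at $(x_0,y_1)$, give
\[
\hat x_2-\lambda\hat\xi_2\in\mathcal V_{x_1}^\perp,\qquad\check y_0-\lambda'\check\zeta_0\in\mathcal U_{y_1}^\perp .
\]
By (c) at $(x_1,y_1)$, these two vectors are orthogonal. Expanding their inner product yields
\begin{equation}\label{eq:identity}
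s(x_2,y_0)=\lambda'\,s(x_2,\zeta_0)+\lambda\,s(\xi_2,y_0)-\lambda\lambda'\kappa(p_0,q_2).
\end{equation}
The function $p\mapsto s(x_2,\zeta(p))$ is convex and vanishes at $p_2$. Since $(p_2,p_0,p_1)$ is lopsided, \eqref{eq:kappa} gives
\[
s(x_2,\zeta_0)\le\tfrac15s(x_2,\zeta_1)\le\tfrac25\lambda\kappa_0 .
\]
In the same way $s(\xi_2,y_0)\le\frac25\lambda'\kappa_0$. By~\eqref{eq:identity} and~\eqref{eq:kappa},
\[
s(x_2,y_0)\le\lambda\lambda'\kappa_0\left(\tfrac25+\tfrac25-1\right)<0,
\]
which contradicts~\eqref{eq:s}. \qed

\subsection{Proof of Proposition~\ref{prop:exist}}\label{app:exist}

A \emph{fractional cover} of a set is a finite family of blocks $b$ with coefficients $w_b\ge0$ such that $\sum_bw_b\one_b\ge1$ on that set. We first construct fractional covers of contact sets, and then transfer them to matrices.

\begin{lemma}\label{lem:dual}
In the setting of Theorem~\ref{thm:rigid}, $Z$ has a fractional cover by products $A_b\times B_b$ of relatively open subsets of $\Omega$, with $\sigma(A_b,B_b)<1/4$ and
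\begin{equation}\label{eq:cost}
\sum_bw_b\,\sigma(A_b,B_b)^\delta\big(\omega_1(A_b)+\omega_2(B_b)\big)<\tfrac12 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $Z\ne\emptyset$. For a continuous function $f$ on $Z$, let $\Phi(f)$ be the infimum of the sum in~\eqref{eq:cost} over finite families of open products with $\sigma(A_b,B_b)<1/4$ and $\sum_bw_b\one_{A_b\times B_b}\ge f$ on $Z$. By compactness, $\Phi$ is finite. It is nonnegative and sublinear, and it vanishes on nonpositive functions.

The Hahn--Banach theorem gives a linear functional $\ell\le\Phi$ with $\ell(1)=\Phi(1)$. This functional is positive, so it is represented by a measure $\pi$ on $Z$ of mass $\Phi(1)$. If $A,B$ are open and $\sigma(A,B)<1/4$, then $\pi(A\times B)$ is the supremum of $\ell(f)$ over continuous $f\le\one_{A\times B}$, and~\eqref{eq:frost} follows. It extends to Borel sets by outer regularity of $\omega_1,\omega_2$ and uniform continuity of $s$. Theorem~\ref{thm:rigid} now gives $\Phi(1)=0$.
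\end{proof}

\begin{lemma}\label{lem:step}
For every $\delta>0$ there is $\eta\in(0,1)$ with the following property. Let $S\ge0$ have dimension at most $3$, largest entry $\sigma>0$ and total weight $W$. Then the entries $S_{ij}\le\eta\sigma$ have a fractional cover by blocks of height at most $\sigma/2$ with
\[
\sum_bw_b\max\{\sigma(b),\eta\sigma\}^\delta\,\omega(b)\le\sigma^\delta W .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $S^k$ for a sequence $\eta_k\to0$. Normalize them so that $\sigma=W=1$, and represent them as in Lemma~\ref{lem:normal}. Omitting the index $k$ from this representation, define on $\Omega$
\[
\phi^k(x)=\max_j\big(\la x,y_j\ra-\psi_j\big),\qquad\psi^k(y)=\max_{x\in\Omega}\big(\la x,y\ra-\phi^k(x)\big).
\]
These functions are convex, uniformly bounded and uniformly Lipschitz. The associated function $s^k$ of~\eqref{eq:s} is nonnegative. Also $\phi^k(x_i)\le\phi_i$ and $\psi^k(y_j)\le\psi_j$, so
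\[
S^k_{ij}=s^k(x_i,y_j)+a_i+a'_j\qquad\text{with }a_i,a'_j\ge0 .
\]
Let $\omega_1^k$ and $\omega_2^k$ be the measures that put the row weights at the points $x_i$ and the column weights at the points $y_j$. Along a subsequence, $\phi^k$ and $\psi^k$ converge uniformly, and $\omega^k_1$ and $\omega^k_2$ converge weakly. Apply Lemma~\ref{lem:dual} to the limits.

For $h>0$ put $A^h=\{x\in\Omega:\operatorname{dist}(x,\Omega\setminus A)>h\}$. The sets
\[
O_h=\Big\{\sum_bw_b\one_{A_b^h\times B_b^h}\ge1\Big\}
\]
are open and increase as $h$ decreases, and their union contains $Z$. Fix $h$ with $Z\subset O_h$. The limit $s$ is bounded away from zero outside $O_h$. For large $k$, every entry $S^k_{ij}\le\eta_k$ therefore has $(x_i,y_j)\in O_h$. It also has $a_i,a'_j\le\eta_k$. These entries are thus fractionally covered, with the coefficients $w_b$, by the nonempty sets among
\[
b^k=\{i:x_i\in A_b^h,\ a_i\le\eta_k\}\times\{j:y_j\in B_b^h,\ a'_j\le\eta_k\}.
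\]
Uniform convergence gives $\sigma(b^k)\le\sigma(A_b,B_b)+o(1)$, which is eventually at most $1/2$. The closures of $A_b^h$ and $B_b^h$ lie in $A_b$ and $B_b$, so weak convergence gives $\omega(b^k)\le\omega_1(A_b)+\omega_2(B_b)+o(1)$. The family is finite. By~\eqref{eq:cost}, $S^k$ is not a counterexample when $k$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Take $\eta$ from Lemma~\ref{lem:step}, and scale so that $t=1$. We claim that, in every block $b_0$, the entries at most $1$ have a fractional cover by blocks of height at most $1/\eta$ with
\[
\sum_bw_b\,\omega(b)\le\max\{\sigma(b_0),1\}^\delta\,\omega(b_0).
\]
We use induction on the size of $b_0$. If $\sigma(b_0)\le1/\eta$, take $b_0$ itself. Otherwise $1<\eta\sigma(b_0)$, and Lemma~\ref{lem:step} fractionally covers these entries by blocks of smaller height, hence of smaller size. Apply the induction hypothesis to each of them and multiply the coefficients. The resulting fractional cover has total weight at most
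\[
\sum_bw_b\max\{\sigma(b),1\}^\delta\omega(b)\le\sum_bw_b\max\{\sigma(b),\eta\sigma(b_0)\}^\delta\omega(b)\le\sigma(b_0)^\delta\omega(b_0),
\]
where the sums run over the cover of Lemma~\ref{lem:step}. This proves the claim.

For the whole matrix we obtain a fractional cover of total weight at most $\sigma^\delta W$. In a weighted set cover problem with at most $N$ elements, the least weight of a cover is at most $1+\ln N$ times that of any fractional cover~\cite{Chv}. The proposition follows.
\end{proof}

\end{document}
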